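\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\PGL}{\mathrm{PGL}_n(\R)}
\newcommand{\Hit}{\mathrm{Hit}_n}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\Bin}{\mathcal B^{\mathrm{in}}}
\newcommand{\Bout}{\mathcal B^{\mathrm{out}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{The earthquake flow on the $\PGL$--Hitchin component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mirzakhani proved that Thurston's earthquake flow is ergodic. We determine what a typical earthquake does to a Hitchin character in $\PGL$ when $n\geq 3$. The character inflates. Outside a set of times $t$ of logarithmic density zero, its Hilbert lengths are uniformly $t^{\alpha+o(1)}$ times those of a hyperbolic metric, and its entropy is $t^{-\alpha+o(1)}$. In a distinguished direction, which is the only one when $n=3$, the exponent is $\alpha=\theta/(1+\theta)$, where $\theta$ is a Lyapunov exponent of the Kontsevich-Zorich cocycle. In the other directions $\alpha=\frac12$.
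\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $S$ be a closed oriented surface of genus at least $2$, with mapping class group $\Mod$. The \emph{Hitchin component} $\Hit(S)$ consists of the conjugacy classes of those homomorphisms $\rho\colon\pi_1(S)\to\PGL$ that can be deformed to the monodromy of a hyperbolic metric, composed with the irreducible representation of $\mathrm{PSL}_2(\R)$ \cite{Hit}. For $n=2$ this is Teichm\"uller space. By \cite{Lab, FocGon}, each nontrivial $\gamma\in\pi_1(S)$ has a positive \emph{Hilbert length} $\ell_\gamma(\rho)$, the logarithm of the ratio between the largest and smallest moduli of the eigenvalues of $\rho(\gamma)$. The \emph{entropy} of $\rho$ is the exponential growth rate of the number of conjugacy classes of length at most $L$.

When $n=2$, Thurston's earthquakes define a flow on the bundle of unit length measured laminations over moduli space. Mirzakhani \cite{Mir} proved that this flow is measurably isomorphic to the Teichm\"uller horocycle flow. It is therefore ergodic for a finite measure, and a typical earthquake path equidistributes. Her proof uses the shear coordinates of a maximal geodesic lamination \cite{Thu, Bon}, and the fact that the Weil-Petersson form has constant coefficients in these coordinates \cite{SozBon}.

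Both ingredients are now available for every $n$. Given a maximal lamination $\lambda$, Bonahon and Dreyer \cite{BonDre} parametrize $\Hit(S)$ by triangle invariants $\tau$ and shearing invariants $\sigma^1,\dots,\sigma^{n-1}$. Bonahon, S\"ozen and Zeybek \cite{BSZ} show that the Atiyah-Bott-Goldman form has constant coefficients in this parametrization. Suppose that $\lambda$ carries a transverse measure, and that $v\in\R^{n-1}$ is \emph{symmetric}, meaning that $v_a=v_{n-a}$. The \emph{earthquake in the direction $v$} adds $tv_a$ times this measure to $\sigma^a$, and leaves $\tau$ alone. It is a special case of the cataclysms of \cite{Dre}, and a limit of Goldman twist flows \cite{Jun}.

The measured lamination has $n-1$ lengths $\ell^1,\dots,\ell^{n-1}$, one for each simple root, which earthquakes along $\lambda$ do not change. Let $\PP$ be the space of pairs $(\rho,\lambda)$ with $\sum_a\ell^a=1$. The Goldman volume and the Thurston measure induce a measure on $\PP$, which is invariant under $\Mod$ and under earthquakes. One choice of direction stands out, namely $v=(\ell^1,\dots,\ell^{n-1})$. We call the resulting flow the \emph{Jordan earthquake flow}, since this vector plays the role of the Jordan projection of $\lambda$. When $n=3$ there is no other direction, up to scale.

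This article determines the typical long term behavior of these flows. The answer involves the Kontsevich-Zorich cocycle over the principal stratum of quadratic differentials on $S$, with its Masur-Veech measure. Let $\theta^+$ be its top Lyapunov exponent on $H^1(S;\R)$. Let $\theta^-$ be its second exponent on the anti-invariant cohomology of the orientation double cover, the first being normalized to $1$. Set
$$
\theta=\theta^+ \ \text{ if } n=3,\qquad\qquad \theta=\max\{\theta^+,\theta^-\}\ \text{ if } n\geq4 .
$$
Then $\theta>0$ by \cite{Tre}, and $\theta<1$ by \cite{For}. Recall that the \emph{logarithmic density} of $A\subset[1,\infty)$ is the limit of $\frac1{\log T}\int_{A\cap[1,T]}\frac{dt}t$ as $T\to\infty$.

\begin{thm}
\label{thm:Main}
Let $n\geq3$. Consider one of the following flows, with the indicated exponent:
\begin{enumerate}
\item the Jordan earthquake flow, and $\alpha=\dfrac\theta{1+\theta}$;
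\item for $n\geq 4$, the earthquake flow in a fixed direction $v\neq0$, and $\alpha=\dfrac12$.
\end{enumerate}
For almost every $(\rho,\lambda)\in\PP$, with earthquake path $\rho_t$, there are hyperbolic metrics $X_t$ on $S$ and a set of times of logarithmic density $1$ along which
$$
\ell_\gamma(\rho_t)=t^{\alpha+o(1)}\,\ell_\gamma(X_t)
$$
uniformly over all nontrivial $\gamma\in\pi_1(S)$. Along this set, the systole of $X_t$ is $t^{o(1)}$.
\end{thm}

In particular, Mirzakhani's theorem fails for every $n\geq3$, and at a definite rate.

\begin{cor}
\label{cor:Entropy}
Along the same set of times, $\rho_t$ has entropy $t^{-\alpha+o(1)}$ and systole $t^{\alpha+o(1)}$. None of these flows preserves an absolutely continuous probability measure on $\PP/\Mod$.
\end{cor}

For instance, $\mathrm{Hit}_3(S)$ is the space of convex projective structures on $S$ \cite{ChoGol}. A typical earthquake makes the entropy of such a structure decay like $t^{-\theta^+/(1+\theta^+)}$. Thus the exponent $\theta^+$, which governs the deviation of homology classes of long leaves \cite{Zor, For}, can be read off the length spectra of convex projective surfaces.

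\begin{rem}
In case (2), Proposition~\ref{prop:NormalForm} also provides a $\Mod$--invariant function that grows linearly along almost every orbit, so the flow on $\PP/\Mod$ is totally dissipative. In case (1), we do not prove that the path diverges along \emph{all} times. Returns to a compact set at times of logarithmic density $0$ are not excluded.
\end{rem}

\begin{rem}
The restriction to almost every point is needed, even away from the Fuchsian locus. For $n\geq4$, each locus where $w=0$ and $(\kappa,\beta)$ is fixed, in the notation of Proposition~\ref{prop:NormalForm}, carries a copy of the Masur-Veech measure that is invariant and ergodic for the Jordan earthquake flow.
\end{rem}

Theorem~\ref{thm:Main} is proved as Theorem~\ref{thm:Main2} in \S\ref{sect:Proof}. In \S\ref{sect:Normal}, we write the earthquake flow as a linear extension of the horocycle flow. The technical core is \S\ref{sect:Lengths}, which bounds all the Hilbert lengths of a character, from above and from below, by those of a flat surface. These bounds are applied to the flat surface obtained by following the horocycle flow for time $t$ and then the Teichm\"uller flow for time $s$. Seen from that surface, the coordinates of $\rho_t$ consist of a main term of size $e^s$ and of a remainder. In case (1), \S\ref{sect:Cocycle} shows that the remainder has size about $(te^{-s})^\theta$. The two sizes agree when $e^s=t^{\theta/(1+\theta)}$, which explains the exponent.

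The normal form of \S\ref{sect:Normal} is built on Mirzakhani's conjugacy, which Calderon and Farre \cite{CalFar} extended to all laminations for $n=2$. Our norms are modeled on that of \cite{AGY}. The positive matrix products of \S\ref{subsect:Product} go back to \cite{FocGon}. For closed surfaces, versions of them appear in \cite{MMMZ, BarGup}, and Gupta \cite{Gup} uses them to prove that Hilbert lengths are convex. Sequences of Hitchin characters whose entropy tends to $0$ were constructed in \cite{Nie, Zha} and studied in \cite{MarZha}. Along our paths, by contrast, the triangle invariants and the lengths of $\lambda$ stay constant.

\section{The Hitchin component and its earthquakes}

\subsection{Triangle and shearing invariants}

We recall what we need from \cite{BonDre}, in the form given in \cite[\S4]{BSZ}. Let $\lambda$ be a maximal geodesic lamination. A \emph{triangle} is a component of the complement of its preimage in the universal cover $\wt S$. If the triangle $T'$ separates $T$ from $T''$, then so do exactly two of its sides, and these meet at a vertex $\xi$. We say that $T'$ is \emph{left} or \emph{right} according to the position of $\xi$ for a traveler going from $T$ to $T''$.

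A Hitchin representation assigns a flag in $\R^n$ to each point of $\partial_\infty\wt S$. The \emph{triangle invariants} $\tau^{abc}(T,\xi)$, with $a,b,c\geq1$ and $a+b+c=n$, are the logarithms of the triple ratios of the flags at the vertices of $T$, read counterclockwise from $\xi$. They determine this flag triple up to $\PGL$. The \emph{shearing invariants} $\sigma^a(T,T')$, with $1\leq a\leq n-1$, are attached to pairs of distinct triangles; their definition is recalled in \S\ref{subsect:Product}. Put $c^a(T,\xi)=\sum_{b+c=n-a}\tau^{abc}(T,\xi)$. Then $\sigma^a(T',T)=\sigma^{n-a}(T,T')$ and, when $T'$ separates $T$ from $T''$,
\begin{equation}
\label{eqn:QuasiAdd}
\sigma^a(T,T'')=\sigma^a(T,T')+\sigma^a(T',T'')-
\begin{cases}c^a(T',\xi)&\text{if $T'$ is left}\\ c^{n-a}(T',\xi)&\text{if $T'$ is right.}\end{cases}
\end{equation}
Let $V(\lambda)$ be the finite-dimensional space of $\pi_1(S)$--invariant pairs $(\tau,\sigma)$ that satisfy these relations and the rotation symmetry of triple ratios. We write $|\tau|$ for the largest of the $|\tau^{abc}(T,\xi)|$, and $|\cdot|$ for the maximum norm of $\R^{n-1}$. Each $\sigma^a$ defines a relative homology class $[\sigma^a]$ in the orientation double cover of a train track neighborhood of $\lambda$. The covering involution sends it to $-[\sigma^{n-a}]$.

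\begin{thm}[\cite{BonDre, BSZ}]
\label{thm:Coordinates}
The invariants $(\tau,\sigma)$ identify $\Hit(S)$ with the open cone in $V(\lambda)$ where $[\mu]\cdot[\sigma^a]>0$ for every $a$ and every nonzero transverse measure $\mu$ of the orientation cover of $\lambda$. In these coordinates the Atiyah-Bott-Goldman form has constant coefficients, so the Goldman volume is a Lebesgue measure. \qed
\end{thm}

\subsection{Symmetric and antisymmetric parts}
\label{subsect:Splitting}

Let $\HH(\lambda)$ be the space of \emph{transverse cocycles}. These are the invariant functions of pairs of triangles that are symmetric, and additive in the sense of (\ref{eqn:QuasiAdd}) with no correction term. This space carries Thurston's symplectic form $\langle\ ,\ \rangle$. We normalize it so that, for $n=2$, the pairing $\langle y,\sigma\rangle$ is the hyperbolic length of the transverse measure $y$ \cite{Bon}.

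Given $(\tau,\sigma)\in V(\lambda)$, attach a number $b^a(T,k)$ to each side $k$ of each triangle $T$, by requiring that $b^a(T,k)+b^a(T,k')=\frac12(c^a+c^{n-a})(T,\xi)$ whenever $k$ and $k'$ meet at $\xi$. If $k$ and $k'$ are now the sides of $T$ and $T'$ that face each other, set
\begin{align*}
x^a(T,T')&=\tfrac12(\sigma^a+\sigma^{n-a})(T,T')-b^a(T,k)-b^a(T',k'),\\
d^a(T,T')&=\tfrac12(\sigma^a-\sigma^{n-a})(T,T').
\end{align*}
By (\ref{eqn:QuasiAdd}), $x^a=x^{n-a}$ belongs to $\HH(\lambda)$. The function $d^a$ is antisymmetric, and additive up to $O(|\tau|)$. We obtain a splitting
$$
V(\lambda)=\HH(\lambda)^{\lfloor n/2\rfloor}\oplus V'(\lambda),
$$
where $V'(\lambda)$ is defined by the vanishing of all the $x^a$. Note that
\begin{equation}
\label{eqn:SumShears}
\textstyle\sum_a\sigma^a(T,T')=\sum_a x^a(T,T')+O(|\tau|).
\end{equation}
For $f\in\HH(\lambda)$ and a symmetric vector $v$, let $f\otimes v\in V(\lambda)$ be the element with $\tau=0$ and $\sigma^a=v_af$.

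\subsection{Earthquakes}

Call a measured lamination \emph{generic} if its support $\lambda$ is maximal and minimal, with uniquely ergodic orientation cover. Generic laminations have full Thurston measure \cite{Mas, Vee}, and we consider no others. Let $y\in\HH(\lambda)$ denote the transverse measure.

\begin{lem}
\label{lem:Cone}
The cone of Theorem~{\upshape\ref{thm:Coordinates}} is defined by the inequalities $\ell^a=\langle y,x^a\rangle>0$.
\end{lem}

\begin{proof}
Up to scale, the only transverse measure of the orientation cover is the lift $\wh y$ of $y$. Its class is anti-invariant under the covering involution while that of $d^a$ is invariant, so they have intersection $0$. The terms $b^a$ are represented by arcs in the boundary of the train track neighborhood, which miss the lamination. Hence $[\wh y]\cdot[\sigma^a]=[\wh y]\cdot[x^a]$, a positive multiple of $\langle y,x^a\rangle$.
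\end{proof}

The earthquake in the direction $v$ is the translation by $t\,y\otimes v$. It preserves each $\ell^a$, and therefore the cone. By Theorem~\ref{thm:Coordinates} it preserves the Goldman volume, and so does the Jordan earthquake. The measure on $\PP$ is obtained from the product of the Goldman and Thurston measures by the usual coning in the lamination variable.

\section{A normal form for the earthquake flow}
\label{sect:Normal}

\subsection{Quadratic differentials}
\label{subsect:Flat}

Let $\Q$ be the space of marked quadratic differentials on $S$ with area $1$ and simple zeros. We use flat charts $(x,y)$ in which $y$ increases upward and $x$ increases \emph{to the left}. The group $\mathrm{SL}_2(\R)$ acts on $\Q$, and we set
$$
g_s=\begin{pmatrix}e^{-s}&0\\0&e^{s}\end{pmatrix},\qquad u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
$$
The Masur-Veech probability measure on $\Q/\Mod$ is invariant under $\mathrm{SL}_2(\R)$ and ergodic under $g_s$ \cite{Mas, Vee}. Let $\dist_q$ be the flat distance of $q$ in $\wt S$, and $\ell_\gamma(q)$ the flat length of $\gamma$.

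Call $q$ \emph{generic} if its horizontal foliation corresponds to a generic measured lamination $\lambda$. Then $q$ has no horizontal saddle connection, and every infinite horizontal ray is dense in $S$. We identify the triangles of $\lambda$ with the zeros of $q$ in $\wt S$. The three vertices of a triangle correspond to the three horizontal separatrices of the zero, which bound three sectors of angle $\pi$.

At a zero, a flat geodesic makes angles at least $\pi$ on both sides, so it passes from one sector to another. Each zero on the geodesic from $T$ to $T'$ therefore separates its two neighbors, and the whole geodesic can be drawn going upward in successive charts. Let $x_q(T,T')$ and $y_q(T,T')$ be the total increments of $x$ and $y$ along it. They can also be computed along any path from $T$ to $T'$ made up of upward and horizontal segments. Both functions belong to $\HH(\lambda)$, and $y_q$ is the transverse measure.

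\begin{thm}[\cite{Thu, Bon, Mir}]
\label{thm:Mirzakhani}
The map $q\mapsto(y_q,x_q)$ is a bijection from generic elements of $\Q$ to pairs $(y,x)$, where $y$ is a generic measured lamination and $x\in\HH(\lambda)$ satisfies $\langle y,x\rangle=1$. It sends the Masur-Veech measure class to the class induced by the Thurston measure in $y$ and the Lebesgue measure in $x$.

Periods along saddle connections identify $\HH(\lambda)$ with the anti-invariant cohomology of the orientation double cover of $q$, and Thurston's form with a multiple of the cup-product. \qed
\end{thm}

\subsection{The normal form}

Let $\HH_q^0\subset\HH(\lambda)$ be the symplectic complement of the plane spanned by $x_q$ and $y_q$. Let $W_q\subset V(\lambda)$ consist of the elements whose components $x^a$ belong to $\HH_q^0$ and add up to $0$. Thus
\begin{equation}
\label{eqn:W}
W_q\cong(\HH_q^0)^{\lfloor n/2\rfloor-1}\oplus V'(\lambda).
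\end{equation}
The matrices $g_s$ and $u_t$ change neither $\lambda$ nor the subspace $W_q$.

\begin{prop}
\label{prop:NormalForm}
The coordinates of a generic point $(\rho,\lambda)\in\PP$ can be uniquely written as
$$
(\tau,\sigma)=x_q\otimes\kappa+y_q\otimes\beta+w,
$$
where $q\in\Q$ has horizontal measured lamination $\lambda$, where $w\in W_q$, and where $\kappa$ and $\beta$ are symmetric vectors with $\kappa_a>0$, $\sum_a\kappa_a=1$ and $\sum_a\beta_a=0$. Moreover $\kappa_a=\ell^a$.

Every such $(q,\kappa,\beta,w)$ with $q$ generic occurs. The correspondence is $\Mod$--equivariant, with $\kappa$ and $\beta$ invariant. It sends the measure class of $\PP$ to that of the Masur-Veech measure times the Lebesgue measure in $(\kappa,\beta,w)$. If $\bar v=\sum_av_a$, the earthquake in the direction $v$ becomes
$$
(q,\kappa,\beta,w)\longmapsto\big(u_{\bar vt}\,q,\ \kappa,\ \beta+t(v-\bar v\kappa),\ w\big).
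$$
\end{prop}

\begin{proof}
Put $x=\sum_ax^a$. Then $\langle y,x\rangle=\sum_a\ell^a=1$, so that $(y,x)=(y_q,x_q)$ for a unique $q$. Decompose each $x^a$ along $\R x\oplus\R y\oplus\HH_q^0$, and note that the coefficient of $x$ is $\langle y,x^a\rangle$. This gives existence and uniqueness. Surjectivity follows from Lemma~\ref{lem:Cone}, and the statement on measures from Theorems~\ref{thm:Coordinates} and \ref{thm:Mirzakhani}. All these maps are Borel, since the invariants are limits of continuous expressions in the flags. Finally, the earthquake replaces $x$ by $x+\bar vty$, and
$$
x\otimes\kappa+t\,y\otimes v=(x+\bar vty)\otimes\kappa+t\,y\otimes(v-\bar v\kappa).\qedhere
$$
\end{proof}

In particular, the Jordan earthquake flow is $(q,\kappa,\beta,w)\mapsto(u_tq,\kappa,\beta,w)$.

\subsection{Norms}

For a generic $q$, define a norm on $V(\lambda)$ by
$$
\|(\tau,\sigma)\|_q=|\tau|+\sup_{T\neq T'}\frac{|\sigma(T,T')|}{\dist_q(T,T')}.
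$$
Let us check that the supremum is finite. The $x^a$ are periods of smooth closed forms on the double cover, so they grow at most linearly with the distance. Among any three triangles, either one separates the other two, or a fourth triangle separates each of them from the others. It follows that $d^a$ is additive up to $O(|\tau|)$ on \emph{all} triples, so it also grows at most linearly.

These norms are $\Mod$--equivariant. If $M$ is a product of matrices $g_s$ and $u_t$, then $\|\cdot\|_{Mq}$ and $\|\cdot\|_q$ differ by a factor at most $\|M\|$. Also $\|x_q\otimes\kappa\|_q\leq|\kappa|$ and, since there are saddle connections arbitrarily close to vertical, $\|y_q\otimes\beta\|_q=|\beta|$.

\section{Estimating Hilbert lengths}
\label{sect:Lengths}

\subsection{Positive matrix products}
\label{subsect:Product}

Suppose that a traveler crosses a side $k$ of a triangle $T$. Let $E$ be the flag at the endpoint of $k$ on the traveler's left, and $F$ the flag at the other endpoint. Consider the bases $(e_1,\dots,e_n)$ of $\R^n$ in which $E$ is the ascending flag and $F$ the descending flag. If the traveler enters $T$, let $\Bin(T)$ be such a basis for which $\sum e_i$ spans the line of the flag at the third vertex. If the traveler leaves $T$, let $\Bout(T)$ be the one for which this line is spanned by $\sum(-1)^ie_i$. These bases are unique up to a scalar, and we view them as elements of $\PGL$. The six bases so attached to $T$ differ by matrices that depend only, and continuously, on the triangle invariants of $T$.

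\begin{lem}
\label{lem:Triangle}
Suppose that the traveler goes through $T$, and that $T$ is left. Let $U(T)$ be the matrix, in the basis $\Bin(T)$, of the unipotent map that sends the flags of the entrance side to those of the exit side. Then $\Bout(T)=\Bin(T)P(T)$, where both $U(T)$ and $P(T)$ are upper triangular, with positive entries on and above the diagonal. If $T$ is right, the same holds with lower triangular matrices.
\end{lem}

\begin{proof}
Let $G$ be the third flag. The triple $(E,F,G)$ has positive triple ratios. By \cite[\S9]{FocGon}, there is a basis adapted to $(E,F)$ in which $G=UF$, for an upper triangular unipotent matrix $U$ that is totally positive. The line of $G$ is spanned by the last column of $U$, which is positive. This basis therefore differs from $\Bin(T)$ by a positive diagonal matrix, and $U(T)$ is totally positive.

The basis $\Bin(T)U(T)$ is adapted to $(E,G)$. In this basis, the line of $F$ is spanned by the last column of $U(T)^{-1}$, whose signs alternate. So $P(T)$ is the product of $U(T)$ with a positive diagonal matrix. For a right triangle, reverse the order of the basis.
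\end{proof}

Now travel from $T$ to $T'$, leaving $T$ through $k$ and entering $T'$ through $k'$. The \emph{slithering map} $\Sigma_{k',k}$ of \cite[\S5.1]{BonDre} sends the flags of $k$ to those of $k'$. It satisfies $\Sigma_{k'',k}=\Sigma_{k'',k'}\Sigma_{k',k}$, and it is the unipotent map of Lemma~\ref{lem:Triangle} for two sides of one triangle. The definition of the shearing invariants by double ratios amounts to
\begin{equation}
\label{eqn:DefShear}
\Bin(T')=\Sigma_{k',k}\,\Bout(T)\,D(T,T'),
\end{equation}
where $D(T,T')$ is diagonal with entries $e^{\delta_i(T,T')}$ such that
$$
\textstyle\delta_a-\delta_{a+1}=\sigma^a,\qquad\sum_i\delta_i=0 .
$$

\begin{lem}
\label{lem:Product}
We have $\Bin(T')=\Bout(T)N(T,T')D(T,T')$, where $N(T,T')$ is the limit of the ordered products
$$
\prod_{j=1}^mD(T,T_j)\,U(T_j)\,D(T,T_j)^{-1}
$$
as the finite family $T_1,\dots,T_m$, listed from $T$ to $T'$, exhausts the triangles separating $T$ from $T'$. In particular, $N(T,T')$ has determinant $1$, and $N(T,T')-\mathrm{Id}$ has nonnegative entries.
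\end{lem}

\begin{proof}
Let $k_j$ and $k_j'$ be the entrance and exit sides of $T_j$. Then
$$
\Sigma_{k_j',k}=\Sigma_{k_j,k}\circ\big(\Sigma_{k,k_j}\Sigma_{k_j',k_j}\Sigma_{k_j,k}\big).
$$
By (\ref{eqn:DefShear}), the term in parentheses has matrix $D(T,T_j)U(T_j)D(T,T_j)^{-1}$ in the basis $\Bout(T)$. Therefore $\Sigma_{k',k}$ is the product of these terms, interspersed with similar conjugates of the slithering maps across the $m+1$ remaining gaps.

By \cite[Lem.~5.2 and 5.3]{BonDre}, the distances to the identity of the maps $\Sigma_{k_j',k_j}$ are summable over all separating triangles. The conjugating maps and the partial products are thus uniformly bounded, and the total distance to the identity of the interspersed factors tends to $0$. These factors can be dropped in the limit.
\end{proof}

\subsection{The upper bound}

\begin{prop}
\label{prop:Upper}
Let $K\subset\Q/\Mod$ be compact, and let $B\geq1$. There is a constant $C$ with the following property. Let $p\in\Q$ be generic and project to $K$. Let $\rho$ have coordinates $(\tau,\sigma)=R\,x_p\otimes\kappa+\eta$ for the horizontal lamination of $p$, where
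$$
R\geq C,\qquad|\tau|\leq B,\qquad\tfrac1B\leq\kappa_a\leq1,\qquad\|\eta\|_p\leq\tfrac R{2B}.
$$
Then $\ell_\gamma(\rho)\leq CR\,\ell_\gamma(p)$ for every $\gamma$.
\end{prop}

\begin{proof}
All constants below depend only on $K$, $B$ and $n$. By compactness, there is a $C_0$ such that any two zeros in $\wt S$ at distance $r$ are joined by at most $C_0r$ saddle connections of length at most $C_0$. Also, a ball of radius $r$ contains at most $C_0e^{C_0r}$ zeros.

Consider such a short saddle connection, from $T$ to $T'$. A triangle $T''$ separates $T$ from $T'$ exactly when one of its separatrices crosses the saddle connection, say at distance $z$ from $T''$. Put $r=\dist_p(T,T'')\leq z+C_0$. If $T''$ is left, the zero lies to the right of the crossing point, so $x_p(T,T'')\leq C_0-z\leq2C_0-r$. Hence
$$
\sigma^a(T,T'')\leq R\kappa_a(2C_0-r)+\tfrac R{2B}r\leq R\big(2C_0-\tfrac r{2B}\big)
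$$
for every $a$. If $T''$ is right, the same bound holds for $-\sigma^a(T,T'')$.

It follows that the factor of $T''$ in Lemma~\ref{lem:Product} is $\mathrm{Id}+O(e^{-Rr/4B})$ when $r\geq8BC_0$. These errors have bounded sum once $R/4B\geq C_0+1$. The other factors are bounded in number, and each has norm $e^{O(R)}$, as does $D(T,T')$. Thus $\log\|N(T,T')D(T,T')\|=O(R)$.

Choose a zero $T$ on a flat axis of $\gamma$, and join it to $\gamma T$ by at most $C_0\ell_\gamma(p)$ short saddle connections. This expresses a conjugate of $\rho(\gamma)$ as a product of matrices $ND$, alternating with bounded changes of basis within a triangle. Normalizing determinants to $\pm1$, the logarithm of the spectral radius of $\rho(\gamma)$ is $O(R\,\ell_\gamma(p))$. The same applies to $\gamma^{-1}$, and $\ell_\gamma(\rho)$ is the sum of these two logarithms.
\end{proof}

\subsection{The lower bound}

Positivity allows us to bound a length from below by a single term of a matrix product.

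\begin{lem}
\label{lem:Chain}
Suppose that $|\tau|\leq B$. Let $(T_j)_{j\in\mathbb Z}$ be triangles such that $T_{j+m}=\gamma T_j$, and such that $T_j$ separates $T_{j-1}$ from $T_{j+1}$. Let $(i_j)$ and $(i_j')$ be $m$--periodic sequences in $\{1,\dots,n\}$ such that
$$
i_{j+1}\geq i_j\quad\text{and}\quad i_{j+1}'\leq i_j'
$$
when $T_j$ is left, with the opposite inequalities when $T_j$ is right. Then, for a constant $C$ depending only on $B$ and $n$,
$$
\ell_\gamma(\rho)\geq\sum_{j=1}^m(\delta_{i_j}-\delta_{i_j'})(T_{j-1},T_j)-Cm .
$$
\end{lem}

\begin{proof}
Rescale each $P(T_j)$ to have determinant $1$. Its nonzero entries are bounded below in terms of $B$. The element $\rho(\gamma)$ is conjugate to
$$
\prod_{j=1}^mN(T_{j-1},T_j)\,D(T_{j-1},T_j)\,P(T_j),
$$
and all factors have nonnegative entries. The spectral radius is at least the $(i_1,i_1)$--entry of this product. By Lemmas~\ref{lem:Triangle} and \ref{lem:Product}, the logarithm of that entry is at least $\sum_j\delta_{i_j}(T_{j-1},T_j)-O(m)$.

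Apply this to $\gamma^{-1}$, with the triangles in reverse order and the indices $n+1-i_j'$. These indices are admissible because the reversal exchanges left and right. Since $\delta_{n+1-i}(T',T)=-\delta_i(T,T')$, adding the two estimates gives the result.
\end{proof}

The next lemma says that any steep segment detects the whole of $V(\lambda)$. A flat segment is \emph{steep} if it makes an angle at most $\frac\pi4$ with the vertical.

\begin{lem}
\label{lem:Detect}
Let $p\in\Q$ be generic. There are constants $r_0$ and $C_1$, with $r_0>0$ smaller than the length of every saddle connection, with the following property. Let $I\subset\wt S$ be an oriented open steep segment of length $r_0$ containing no zero, and let $(\tau,\sigma)\in V(\lambda)$. Then $I$ is crossed by a separatrix of a left triangle $T$ and, further along, by a separatrix of a right triangle $T'$, such that
$$
|x_p(T,T')|\leq C_1\qquad\text{and}\qquad\|(\tau,\sigma)\|_p\leq C_1\big(|\tau|+|\sigma(T,T')|\big).
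$$
\end{lem}

\begin{proof}
First fix an oriented open vertical arc $J$ without zeros. Order the triangles having a separatrix that crosses $J$. By minimality, the crossing points of left triangles are dense in $J$, and so are those of right triangles. Call $(T,T')$ a \emph{test pair} if $T$ is left, $T'$ is right and $T<T'$.

Suppose that $\tau=0$, so that $\sigma$ is additive, and that $\sigma$ vanishes on all test pairs. Given $T_1<T_2$, choose a test pair $(T,T')$ with $T<T_1<T_2<T'$. If $T_i$ is right, then $\sigma(T,T_i)=0$. If $T_i$ is left, then $\sigma(T,T_i)=\sigma(T,T')-\sigma(T_i,T')=0$. Hence $\sigma(T_1,T_2)=0$. Since infinite horizontal rays are dense, every saddle connection can be cut along separatrices into finitely many pieces, each of which slides horizontally into a translate of $J$. Therefore $\sigma=0$.

Because $V(\lambda)$ has finite dimension, there are finitely many test pairs such that $|\tau|+\max|\sigma(T,T')|$ is a norm on $V(\lambda)$. It is equivalent to $\|\cdot\|_p$.

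Now take $r_0$ much smaller than the length of the shortest saddle connection. Each segment $I$ contains a subsegment of length $r_0/4$ at distance at least $r_0/8$ from the zeros. Modulo $\pi_1(S)$, these steep subsegments form a compact family. So there are finitely many oriented vertical arcs $J$ such that, for every $I$, a translate of one of them slides horizontally into $I$, preserving orientations and without meeting a zero. Take $C_1$ large enough for the finitely many test pairs of these arcs.
\end{proof}

\begin{prop}
\label{prop:Lower}
Let $p\in\Q$ be generic, and let $B\geq1$. There is a constant $C=C(p,B)$ with the following property. Let $\rho$ have coordinates $(\tau,\sigma)$ for the horizontal lamination of $p$, where
$$
\textstyle\sum_ax^a=R\,x_p,\qquad R\geq C,\qquad|\tau|\leq B,\qquad\|(\tau,\sigma)\|_p\geq CR .
$$
Then $\ell_\gamma(\rho)\geq R\,\ell_\gamma(p)/C$ for every $\gamma$.
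\end{prop}

\begin{proof}
Represent $\gamma$ by a closed flat geodesic made up of saddle connections $e_1,\dots,e_m$. Write $L=\ell_\gamma(p)$ and $L_h=\sum_j|x_p(e_j)|$, and note that $m\leq L/r_0$. By (\ref{eqn:SumShears}),
\begin{equation}
\label{eqn:Hilbert}
\delta_1-\delta_n=R\,x_p+O(B).
\end{equation}
We estimate the horizontal and vertical parts of the geodesic separately.

\medskip\noindent\textsc{Step 1.} \emph{The horizontal part.}
Let $T_j$ be the zero between $e_j$ and $e_{j+1}$, in a lift of the geodesic. If $T_j$ is right, the angle on the right of the geodesic is the sum of the angles that $e_j$ and $e_{j+1}$ make with the separatrix pointing to the right. This sum is at least $\pi$. When $x_p(e_j)\geq0$ the first angle is at most $\frac\pi2$, so $x_p(e_{j+1})\geq0$. Likewise, if $T_j$ is left, then $x_p(e_j)<0$ implies $x_p(e_{j+1})<0$.

Consequently, Lemma~\ref{lem:Chain} applies with $(i_j,i_j')=(1,n)$ when $x_p(e_j)\geq0$, and $(i_j,i'_j)=(n,1)$ otherwise. By (\ref{eqn:Hilbert}),
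\begin{equation}
\label{eqn:Horizontal}
\ell_\gamma(\rho)\geq R\,L_h-C_2L,
\end{equation}
where $C_2$ depends only on $p$ and $B$.

\medskip\noindent\textsc{Step 2.} \emph{The vertical part.}
Place in the steep saddle connections $e_j$ as many disjoint open segments of length $r_0$ as possible, and let $M\leq L/r_0$ be their number. For each of them, choose a pair $(T,T')$ as in Lemma~\ref{lem:Detect}, equivariantly under $\gamma$. Apply Lemma~\ref{lem:Chain} to the sequence formed by these triangles. From $T$ to $T'$, use the indices $(i,i')$ that maximize $(\delta_i-\delta_{i'})(T,T')$; this maximum is at least $|\sigma(T,T')|$. From $T'$ to the next triangle, use $(1,n)$. This is admissible because $T$ is left and $T'$ is right.

The sum of $x_p$ over all $2M$ intervals of a period is $\sum_jx_p(e_j)\geq-L_h$. After enlarging $C_2$, we get from (\ref{eqn:Hilbert}) that
$$
\ell_\gamma(\rho)\geq\sum_{(T,T')}\big(|\sigma(T,T')|-R\,|x_p(T,T')|\big)-R\,L_h-C_2L .
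$$
Each term of the sum is at least $CR/C_1-B-C_1R$, which exceeds $R$ when $C$ is large. Therefore
\begin{equation}
\label{eqn:Vertical}
\ell_\gamma(\rho)\geq R\,M-R\,L_h-C_2L .
\end{equation}
This inequality is trivially true when $M=0$.

\medskip\noindent\textsc{Step 3.} \emph{Conclusion.}
Adding (\ref{eqn:Vertical}) to twice (\ref{eqn:Horizontal}) gives
$$
3\ell_\gamma(\rho)\geq R(M+L_h)-3C_2L .
$$
A steep $e_j$ contributes at least its length divided by $2r_0$ to $M$. Any other $e_j$ contributes at least its length divided by $\sqrt2$ to $L_h$. So $M+L_h\geq cL$ for some $c=c(p)>0$, and the result follows for $C$ large enough.
\end{proof}

\section{The Kontsevich-Zorich cocycle along horocycles}
\label{sect:Cocycle}

If $q'$ is obtained from a generic $q$ by applying matrices $g_s$ and $u_t$, set
$$
\Lambda(q,q')=\sup_{w\in W_q-\{0\}}\frac{\|w\|_{q'}}{\|w\|_q}.
$$
The norms $\|\cdot\|_q$ turn the spaces $W_q$ into a linear cocycle over the flow $g_s$ on $\Q/\Mod$. It is bounded in bounded time, so the Oseledets theorem applies. Finite isotropy groups act isometrically and can be ignored.

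\begin{prop}
\label{prop:Growth}
For almost every $q\in\Q$, as $r$ and $r'$ tend to $+\infty$,
\begin{align*}
\log\Lambda(q,g_rq)&=\theta r+o(r),\\
\log\Lambda(g_{-r}q,\ g_{-r'}u_1q)&=\theta(r+r')+o(r+r').
\end{align*}
\end{prop}

\begin{proof}
We first identify the cocycle, using (\ref{eqn:W}). By Theorem~\ref{thm:Mirzakhani}, $\HH_q^0$ is the complement of the tautological plane in the anti-invariant Kontsevich-Zorich bundle. Its extreme exponents are $\pm\theta^-$, and it occurs in $W_q$ exactly when $n\geq4$.

In $V'(\lambda)$, consider the subspace where $\tau=0$. There each $d^a$ is antisymmetric, invariant and additive on all triples, so it is the same thing as a class in $H^1(S,Z;\R)$, where $Z$ is the zero set of $q$. This subspace is the sum of $\lfloor\frac{n-1}2\rfloor\geq1$ copies of $H^1(S,Z;\R)$. Each copy is an extension of $H^1(S;\R)$ by the space of functions on $Z$ modulo constants. The latter space has an invariant norm, and so does the space of triangle invariants.

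Thus $W_q$ has a filtration, invariant under $g_s$ and $u_t$, whose successive quotients are copies of $\HH_q^0$, copies of $H^1(S;\R)$, and bundles with an invariant norm.

On $\HH_q^0$ and $H^1(S;\R)$, we can compare the norm induced by $\|\cdot\|_q$ with the Hodge norm. Let $f(q)$ be the logarithm of the largest ratio between the two. This is a finite measurable function on $\Q/\Mod$, and it is uniformly Lipschitz along orbits of $g_s$. By the ergodic theorem, $f(g_sq)/s$ converges almost everywhere as $s\to\pm\infty$. By recurrence, the limit is $0$. The two norms therefore give the same exponents.

The exponents of a filtered cocycle are those of its successive quotients, so the extreme exponents of $W_q$ are $\pm\theta$. This proves the first estimate. Applying the Oseledets theorem backward at $q$ and at $u_1q$, and using
$$
\Lambda(g_{-r}q,\,g_{-r'}u_1q)\leq\Lambda(g_{-r}q,\,q)\,\Lambda(q,\,u_1q)\,\Lambda(u_1q,\,g_{-r'}u_1q),
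$$
we also get the upper bound in the second estimate.

For the lower bound, it suffices to consider a subquotient $\HH_q^0$ or $H^1(S;\R)$ with top exponent $\theta$. By the above property of $f$, we may use the Hodge norm. Let $h=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. The matrices
$$
g_{-r}hg_r=\begin{pmatrix}1&0\\e^{-2r}&1\end{pmatrix},\qquad g_{r'}hu_{-1}g_{r'}=\begin{pmatrix}e^{-2r'}&-1\\1&0\end{pmatrix}
$$
are bounded. They send $g_{-r}q$ to $g_{-r}hq$, and $g_{-r'}u_1q$ to $g_{r'}hq$, and they change Hodge norms by a bounded factor. We are therefore reduced to the norm of the Kontsevich-Zorich cocycle from $g_{-r}hq$ to $g_{r'}hq$. Since $h$ preserves the Masur-Veech measure, $hq$ is regular for the two-sided Oseledets theorem for almost every $q$. That norm is then $e^{\theta(r+r')+o(r+r')}$.
\end{proof}

\section{Proof of the main theorem}
\label{sect:Proof}

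We can now prove Theorem~\ref{thm:Main}, in a form that specifies the metrics $X_t$.

\begin{thm}
\label{thm:Main2}
Consider one of the flows of Theorem~{\upshape\ref{thm:Main}}, with its exponent $\alpha$. Let $(\rho,\lambda)\in\PP$ correspond to $(q,\kappa,\beta,w)$. Put $q_t=u_{\bar vt}q$, where $\bar v=1$ for the Jordan earthquake flow. Let $X_t$ be the hyperbolic metric conformal to $g_{\alpha\log t}\,q_t$, and set
$$
\Delta_t=\sup_{\gamma\neq1}\Big|\log\frac{\ell_\gamma(\rho_t)}{\ell_\gamma(X_t)}-\alpha\log t\Big|+\big|\log\mathrm{systole}(X_t)\big| .
$$
Then, for almost every $(\rho,\lambda)$, the ratio $\Delta_t/\log t$ tends to $0$ along a set of times of logarithmic density $1$.
\end{thm}

\begin{proof}
Fix an integer $B$, and restrict attention to the points where $|\tau|\leq B$ and $\kappa_a\geq1/B$. These conditions are invariant under the flow. Fix a small $\epsilon>0$. By a diagonal argument, it is enough to prove that the times where $\Delta_t>11\epsilon\log t$ almost surely have logarithmic density $0$.

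\medskip\noindent\textsc{Step 1.} \emph{Two reference surfaces.}
The set of $p$ for which a given constant works in Proposition~\ref{prop:Lower} is $\Mod$--invariant. It is defined by a universal quantifier over Borel conditions, so it is coanalytic, hence measurable. We can therefore choose a compact set $K\subset\Q/\Mod$ of positive measure, and one constant $C$, such that Propositions~\ref{prop:Upper} and \ref{prop:Lower} hold with this constant at all generic points of $K$.

Let $\zeta>0$. By Egorov's theorem, there is a set $\Omega\subset\Q/\Mod$ of measure greater than $1-\zeta$ such that the following two properties hold uniformly for $q'\in\Omega$:
\begin{enumerate}
\item[(i)] the second estimate of Proposition~\ref{prop:Growth}, at the point $q'$;
\item[(ii)] the proportion of time spent in $K$ by the forward and the backward $g_s$--orbit of $u_{\bar v}q'$ converges to the measure of $K$.
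\end{enumerate}

Write $L=\log t$ and $q'=g_{L/2}\,q$, and call $t$ \emph{good} if $q'$ projects to $\Omega$. By the ergodic theorem, for almost every $q$, the good times have logarithmic density greater than $1-\zeta$. Since $u_{\bar vt}=g_{-L/2}\,u_{\bar v}\,g_{L/2}$,
$$
g_sq_t=g_{s-L/2}\,u_{\bar v}\,q'.
$$
By (ii), for every large good $t$ there are
$$
s_-\in[(\alpha-2\epsilon)L,(\alpha-\epsilon)L]\qquad\text{and}\qquad s_+\in[(\alpha+\epsilon)L,(\alpha+2\epsilon)L]
$$
such that $p_\pm=g_{s_\pm}q_t$ project to $K$. We choose $s_\pm$ measurably, in terms of $q$ and $t$ only.

By Proposition~\ref{prop:NormalForm}, if $p=g_sq_t$, the coordinates of $\rho_t$ are
$$
e^s\,x_p\otimes\kappa+\eta,\qquad\text{where }\ \eta=e^{-s}\,y_p\otimes\beta_t+w\ \text{ and }\ \beta_t=\beta+t(v-\bar v\kappa).
$$
Let $\eta$ be understood with $s=s_\pm$ at $p_\pm$. We claim that
\begin{equation}
\label{eqn:Claim}
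e^{-s_+}\|\eta\|_{p_+}\longrightarrow0\qquad\text{and}\qquad e^{-s_-}\|\eta\|_{p_-}\longrightarrow\infty
\end{equation}
as $t\to\infty$ along good times, almost surely, after discarding a set of times of logarithmic density $0$.

\medskip\noindent\textsc{Step 2.} \emph{Proof of {\upshape(\ref{eqn:Claim})} for the Jordan earthquake flow.}
Here $\beta_t=\beta$, so the first term of $\eta$ tends to $0$. Take $\epsilon$ so small that $2\epsilon<\alpha<\frac12-2\epsilon$. Property (i), with $r=L/2$ and $r'=L/2-s_\pm$, gives
$$
\log\Lambda(q,p_\pm)=\theta(L-s_\pm)+o(L).
$$
The exponent $\alpha$ is defined so that $\theta(1-\alpha)=\alpha$. Therefore
$$
\theta(L-s_+)\leq\alpha L\leq s_+-\epsilon L\qquad\text{and}\qquad\theta(L-s_-)\geq\alpha L\geq s_-+\epsilon L .
$$
The first half of (\ref{eqn:Claim}) follows. The second half holds along the times where $\|w\|_{p_-}\geq t^{-\epsilon/2}\Lambda(q,p_-)$.

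Fix $q$ and a ball in $W_q$. For each $t$, there is a linear form on $W_q$ that is bounded in absolute value by $\|\cdot\|_{p_-}$, and whose dual norm with respect to $\|\cdot\|_q$ is $\Lambda(q,p_-)$. The vectors $w$ that violate the last inequality thus lie in a slab of width $O(t^{-\epsilon/2})$, and their measure in the ball is $O(t^{-\epsilon/2})$. Since $\int_1^\infty t^{-\epsilon/2}\frac{dt}t$ is finite, Fubini's theorem shows that, for almost every $w$, the violating times have finite measure for $\frac{dt}t$. They have logarithmic density $0$.

\medskip\noindent\textsc{Step 3.} \emph{Proof of {\upshape(\ref{eqn:Claim})} for a fixed direction.}
Now $n\geq4$ and $\alpha=\frac12$. The vector $\kappa$ varies in a simplex of positive dimension and $v\neq0$, so $v\neq\bar v\kappa$ almost surely. Hence $|\beta_t|$ is comparable to $t$, and the first term of $\eta$ has norm comparable to $te^{-s}$. This is at most $t^{1/2-\epsilon}$ at $s_+$, and at least $t^{1/2+\epsilon}$ at $s_-$.

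The surfaces $p_\pm$ differ from $q'$ by matrices of norm $O(t^{2\epsilon})$. By the first estimate of Proposition~\ref{prop:Growth},
$$
\|w\|_{p_\pm}\leq t^{\theta/2+2\epsilon+o(1)}.
$$
Because $\theta<1$, this is at most $t^{1/2}$ for $\epsilon$ small and $t$ large. This proves (\ref{eqn:Claim}).

\medskip\noindent\textsc{Step 4.} \emph{Conclusion.}
By (\ref{eqn:Claim}), for large $t$ we can apply Proposition~\ref{prop:Upper} at $p_+$ with $R=e^{s_+}$. Since $\|x_p\otimes\kappa\|_p\leq1$, we can also apply Proposition~\ref{prop:Lower} at $p_-$ with $R=e^{s_-}$. For every $\gamma$, we obtain
$$
C^{-1}t^{\alpha-2\epsilon}\,\ell_\gamma(p_-)\leq\ell_\gamma(\rho_t)\leq C\,t^{\alpha+2\epsilon}\,\ell_\gamma(p_+).
$$
On the compact set $K$, flat lengths are uniformly comparable to the lengths of the conformal hyperbolic metrics, whose systoles are bounded above and below. The Riemann surfaces of $p_\pm$ are $t^{4\epsilon}$--quasiconformal to $X_t$. By Wolpert's inequality \cite{Wol}, the corresponding hyperbolic lengths differ by a factor at most $t^{4\epsilon}$. Therefore $\Delta_t\leq10\epsilon\log t+O(1)$.

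So the times where $\Delta_t>11\epsilon\log t$ have upper logarithmic density at most $\zeta$. Letting $\zeta$ tend to $0$ along a sequence completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~{\upshape\ref{cor:Entropy}}]
A hyperbolic metric has entropy $1$, and the estimate of Theorem~\ref{thm:Main} is uniform in $\gamma$. This gives the statements on the entropy and the systole.

Suppose that $\PP/\Mod$ has an absolutely continuous invariant probability measure. For some $c>0$, the set where the entropy is at least $c$ has positive measure. By the ergodic theorem, a positive measure set of orbits visits this set at times of positive density, hence of positive logarithmic density. This contradicts the decay of the entropy.
\end{proof}

\end{document}
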